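\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem*{MainTheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{Question}[Theorem]{Question}
\newtheorem{Definition}[Theorem]{Definition}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\lk}{lk}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\wX}{\widehat{X}}
\newcommand{\hd}{\hat{d}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Geometrically finite representations of cubulated groups with cusps}
\author{Claude}
\date{Autonomous unpublished manuscript}

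\begin{document}
\maketitle

\begin{abstract}
We determine which cocompactly cubulated groups are geometrically finite Kleinian groups with cusps. We show that a cocompactly cubulated group which is hyperbolic relative to a nonempty collection of infinite virtually abelian subgroups embeds in $\Isom(\HH^n)$, for some $n$, as a geometrically finite group with exactly these cusps. It follows that every limit group is a geometrically finite Kleinian group. We also classify the irreducible 3-manifolds with empty or toroidal boundary whose fundamental groups are virtually Kleinian.
\end{abstract}

\section{Introduction}

\subsection{Statement of Main Result}

A \emph{Kleinian group} is a discrete subgroup of $\Isom(\HH^n)$, where $n$ is arbitrary. Deciding which abstract groups are Kleinian is a basic problem of the subject; see Kapovich's survey \cite{kap}. Natural candidates are found among the \emph{cubulated} groups, those acting properly and cocompactly on a $CAT(0)$ cube complex. Douba, Fl\'echelles, Weisman, and Zhu state the problem for word hyperbolic cubulated groups as Question 1.1 of \cite{dfwz}. Our goal is to answer its counterpart for groups with cusps.

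\begin{Question}\label{question}
Let $G$ be a cubulated group which is hyperbolic relative to a nonempty collection of infinite virtually abelian subgroups. Is $G$ a geometrically finite Kleinian group having these subgroups as its cusps?
\end{Question}

The earlier constructions that we know of mostly concern word hyperbolic groups. Desgroseilliers-Haglund \cite{dh} found convex cocompact representations for groups acting on certain polygonal complexes, and Douba-Lee-Marquis-Ruffoni \cite{dlmr} did so for a large class of right-angled Coxeter groups. The main result of \cite{dfwz} covers all word hyperbolic cubulated groups, but it produces Anosov representations in higher rank. In the presence of cusps one has combination theorems such as that of Baker-Cooper \cite{bc}. These start from pieces whose hyperbolic structures already fit together, so they do not apply to two cusped 3-manifolds glued by an arbitrary homeomorphism of their boundary tori. We answer Question \ref{question} with no restriction on the dimension of the cube complex or the ranks of the cusps.

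\begin{MainTheorem}
Let $G$ be a cubulated group and $\PP$ a nonempty finite collection of infinite subgroups of $G$. The following are equivalent:
\begin{enumerate}
\item Each $P\in\PP$ is virtually abelian, and $G$ is hyperbolic relative to $\PP$.
\item For some $n$, the group $G$ embeds in $\Isom(\HH^n)$ as a geometrically finite subgroup, and $\PP$ is a set of representatives for its conjugacy classes of maximal parabolic subgroups.
\end{enumerate}
\end{MainTheorem}

The proof gives no useful bound on $n$. Our first application is to limit groups, that is, finitely generated fully residually free groups.

\begin{Corollary}\label{limit}
Every limit group is isomorphic to a geometrically finite Kleinian group.
\end{Corollary}

We also obtain a relative version of the theorem of \cite{dfwz}.

\begin{Corollary}\label{anosov}
Let $G$ be virtually compact special and hyperbolic relative to a nonempty collection $\PP$ of infinite virtually abelian subgroups. Then $G$ has a representation which is Anosov relative to $\PP$ in the sense of Zhu-Zimmer \cite{zz}.
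\end{Corollary}

Together with Tidmore's cocompact cubulation of chargeless mixed manifolds \cite{tid}, the main theorem gives a classification for 3-manifolds.

\begin{Theorem}\label{classification}
Let $M$ be a compact, connected, orientable, irreducible 3-manifold with empty or toroidal boundary. Then $\pi_1M$ has a finite index subgroup isomorphic to a Kleinian group iff one of the following holds.
\begin{enumerate}
\item $\pi_1M$ is virtually abelian.
\item Every piece of the geometric decomposition of $M$ is hyperbolic.
\end{enumerate}
In both cases the Kleinian group can be taken to be geometrically finite.
\end{Theorem}

\subsection{Outline for the proof of the main theorem}

The implication $(2)\implies(1)$ is classical \cite{bow93,bow12}. For the converse, let $G$ act on the cube complex $X$. A spacelike vector in a Lorentzian vector space defines a reflection of hyperbolic space in a \emph{mirror}. If mirrors are attached equivariantly to the hyperplanes of $X$, and crossing hyperplanes receive orthogonal mirrors, then multiplying reflections along edge paths gives a representation of $G$.

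The main difficulty can be seen in a square grid stabilized by a peripheral $\ZZ^2$. Each of its two families of hyperplanes gives an isometry. For $\ZZ^2$ to be discrete, both isometries must be parabolic and fix the same point at infinity. So the vectors of each family must have one and the same null vector in their span. This is an exact linear relation, there is one for every flat, and a single hyperplane may cross infinitely many flats.

Our approach to this resembles that of Tidmore \cite{tid}, from whom we take the notion of a framing. He observed that surfaces chosen independently in the blocks of a 3-manifold are incompatible along the tori. His remedy is to fix a \emph{framing} of each torus first, and then to use the flexibility of the hyperbolic blocks to find surfaces true to that framing. We likewise begin by framing each flat of rank $k$ with $k$ slopes. We then use hyperbolicity away from the flats to find mirrors true to the framing, in the sense that each of the $k$ slopes carries four mirrors whose vectors add up to a prescribed null vector.

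Section \ref{framed} defines a \emph{framed mirror system} and so divides the proof into two steps. In both, $G$ satisfies (1) and acts properly and cocompactly on $X$ without inverting hyperplanes.

\begin{Proposition}\label{step1}
The complex $X$ admits a framed mirror system.
\end{Proposition}

\begin{Proposition}\label{step2}
If $X$ admits a framed mirror system, then $(G,\PP)$ satisfies (2).
\end{Proposition}

Several other ingredients are adapted from earlier work. Assigning reflections to orbits of hyperplanes goes back to Haglund-Wise \cite{hw} and is used in \cite{dh,dfwz}. Section \ref{thick} uses the familiar fact that connection probabilities in a percolation form a positive definite kernel. Section \ref{coloring} uses the canonical completion of \cite{hw}, in the form given by Shepherd \cite{she}, and finite quotients compatible with retractions, as in Minasyan \cite{min}. The auxiliary coordinates of Section \ref{representation} are modeled on the embeddings of trees in infinite dimensional hyperbolic space \cite{bim}.

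\textbf{Organization.} Section \ref{background} gives background and defines framed mirror systems. Section \ref{thick} constructs the mirrors that control geodesics away from the flats. Section \ref{coloring} constructs a coloring of the flats, which decides which flats share a null vector. Sections \ref{construction} and \ref{representation} prove Propositions \ref{step1} and \ref{step2}. Section \ref{finale} proves Theorem \ref{classification} and the corollaries.

\section{Background}\label{background}

Until Section \ref{finale}, the pair $(G,\PP)$ satisfies (1) of the main theorem, and $G$ acts properly and cocompactly on a $CAT(0)$ cube complex $X$. After subdividing, no hyperplane is inverted. We write $d$ for the edge path metric, and geodesics of $X$ are edge paths.

\subsection{Cube Complexes and Flats}

By Groves-Manning \cite{gm22} and Reyes \cite{rey}, a proper cocompact cubical action of a group which is hyperbolic relative to virtually abelian subgroups is virtually special. Fix a finite index normal subgroup $G_0$ acting freely on $X$ with special quotient. No hyperplane crosses a $G_0$-translate of itself. Since $G_0$ embeds in a right-angled Artin group \cite{hw}, the group $P_0=P\cap G_0$ is free abelian for each $P\in\PP$.

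\textbf{Flats.} Sageev-Wise \cite{sw} proved that if $H$ is a fully relatively quasiconvex subgroup, then every compact subset of $X$ lies in an $H$-cocompact convex subcomplex. We will choose such a subcomplex $Y_P$ for each $P\in\PP$, and we call the $G$-translates of the $Y_P$ \emph{flats}. Projections to flats are nearest point projections.

\begin{Lemma}\label{flats}
We can choose the flats, and an integer $B$, so that the flats cover $X$ and each of the following projects to a set of diameter at most $B$ in a flat $Y$: a geodesic disjoint from $Y$, the carrier of a hyperplane not crossing $Y$, and a flat other than $Y$.
\end{Lemma}

\begin{proof}
Make any initial choice. A geodesic with large projection to $Y_P$ passes within a uniform distance of $Y_P$ \cite{sis13}. Enlarge $Y_P$ to contain this neighborhood and a fundamental domain for $G$. Projections change by a bounded amount, which proves the first case. The two sides of the carrier of a hyperplane not crossing $Y$ are convex and have the same projection, and one of them misses $Y$. This proves the second case. The third follows from the first after increasing $B$, because distinct flats have uniformly bounded intersections.
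\end{proof}

Consequently, if the endpoints of a geodesic have projections at distance $t>2B+2$ in $Y$, then the geodesic meets $Y$ in a segment of length at least $t-2B-2$.

\textbf{The cusped space.} Attach a combinatorial horoball to the 1-skeleton of each flat $Y$. Its vertices are the pairs $(x,k)$, with $x$ a vertex of $Y$ and $k\geq0$ the \emph{depth}, and $(x,0)$ is identified with $x$. Edges join $(x,k)$ to $(x,k+1)$, and to $(x',k)$ when $0<d(x,x')\leq2^k$. The union of these horoballs is a locally finite hyperbolic graph $(\wX,\hd)$, whose boundary is the Bowditch boundary of $(G,\PP)$ \cite{gm08,sis12}. For vertices of $X$, a bound on $\hd$ gives a bound on $d$. Two vertical rays in one horoball are eventually adjacent, so their union is uniformly quasiconvex. We need the following standard fact.

\begin{Lemma}\label{transition}
There is $r$ such that, for all vertices $x,x'$ of $X$, each vertex of $X$ on an $\wX$-geodesic from $x$ to $x'$ lies within $d$-distance $r$ of each $X$-geodesic from $x$ to $x'$.
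\end{Lemma}

Indeed, an $X$-geodesic far from a base vertex has small Floyd length, and the Floyd completion maps continuously to the Bowditch compactification by Gerasimov \cite{ger}.

\subsection{Framed Mirror Systems}\label{framed}

\textbf{Slopes.} Let $P\in\PP$ have rank $k$, and let $p\in P_0$ be nontrivial. Choose a hyperplane $h$ crossing a combinatorial axis of $p$ \cite{hag}. Since $ph$ does not cross $h$, some halfspace $h^+$ satisfies $ph^+\subsetneq h^+$. Each $P_0$-translate of $h^+$ has the same property. As their hyperplanes do not cross, these translates are totally ordered by inclusion, with finitely many between any two. Hence there is a surjection $\chi\colon P_0\to\ZZ$ such that $qh^+\subset h^+$ iff $\chi(q)\geq0$. We call $\chi$ the \emph{slope} of $h$. Note that $h$ crosses $Y_P$ and $\chi(p)\ne0$.

\textbf{Framings and combs.} Since $p$ was arbitrary, there are hyperplanes $h_1,\dots,h_k$ with linearly independent slopes $\chi_1,\dots,\chi_k$. We fix such a \emph{framing} for each $P$. Write $h_j(i)$ for the hyperplane $qh_j$, where $q\in P_0$ and $\chi_j(q)=i$. Put $\nu=3B+2$. The ordered quadruples
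\[ \big(h_j(0),\,h_j(\nu),\,h_j(2\nu),\,h_j(3\nu)\big) \]
are the \emph{basic combs} of $Y_P$. Their translates by $g\in G$ are \emph{combs} of the flat $gY_P$. The four hyperplanes in a comb are its \emph{teeth}. Two hyperplanes are \emph{linked} if they are equal, or cross, or cross a common flat.

\begin{Lemma}\label{combs}
\begin{enumerate}
\item There is $C$ such that a geodesic of length $t$ in $Y_P$ crosses at least $t/C-C$ consecutive hyperplanes $h_j(i)$, for some $j$. Hence there is $D\geq1$ such that a geodesic of length at least $D$ in a flat crosses all teeth of some comb of that flat.
\item Let $s,s'$ be distinct teeth of a comb of $Y$. Then $Y$ is the only flat crossed by both, and any hyperplane linked to both crosses $Y$.
\end{enumerate}
\end{Lemma}

\begin{proof}
Part (1) holds because $P_0$ is cocompact on $Y_P$ and the slopes are independent. For (2), the carriers of $s$ and $s'$ have projections to $Y$ which are more than $3B$ apart. A counterexample would join these projections by a chain of at most three sets of diameter at most $B$, by Lemma \ref{flats}.
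\end{proof}

A geodesic has a \emph{long overlap} with a flat if it meets it in a segment of length at least $D$.

\textbf{Mirrors.} A \emph{Lorentzian space} is a real vector space with a symmetric form $\ip{\cdot}{\cdot}$ of signature $(n,1)$. A nonzero vector $y$ is \emph{spacelike}, \emph{null}, or \emph{timelike} according as $\ip yy$ is positive, zero, or negative. The reflection in a spacelike vector $e$ is $y\mapsto y-2\ip ye e/\ip ee$. It preserves the future cone.

\begin{Definition}\label{system}
A \emph{mirror system} consists of a Lorentzian space $V$, an isometric action $\sigma$ of $G$ on $V$ with finite image, a fixed vector $v_0$ with $\ip{v_0}{v_0}=-1$, and the following equivariant data. Each flat $Y$ has a null vector $n_Y$ with $\ip{n_Y}{v_0}=-1$. Each hyperplane has finitely many vectors \emph{attached} to it, each labeled \emph{rigid} or \emph{soft}. Rigid vectors are spacelike, and soft vectors $a$ satisfy $\ip aa\geq-1$. We require:
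\begin{enumerate}
\item\label{orth} Distinct vectors attached to one hyperplane are orthogonal, and so are any two vectors attached to crossing hyperplanes.
\item\label{through} Vectors attached to a hyperplane crossing $Y$ are orthogonal to $n_Y$.
\end{enumerate}
Let $R_w$ be the product of the reflections in the rigid vectors of $w$. For a geodesic $\gamma$ crossing $w_1,\dots,w_l$ in this order, let $A_\gamma$ be the span of the vectors $R_{w_1}\cdots R_{w_{i-1}}a$, where $1\leq i\leq l$ and $a$ is a soft vector of $w_i$. Call $\gamma$ \emph{expanding} if $A_\gamma$ contains a timelike vector. The system is \emph{framed} if the following also hold, for some integer $\ell\geq D$.
\begin{enumerate}
\setcounter{enumi}{2}
\item\label{spans} If $\gamma$ is a geodesic of length at least $D$ in a flat $Y$, then $n_Y\in A_\gamma$.
\item\label{dichotomy} Suppose $\gamma_1$ and $\gamma_2$ have length $\ell$ and $\gamma_1\gamma_2$ is a geodesic which is not expanding. Then some flat has a long overlap with both $\gamma_1$ and $\gamma_2$, and no other flat has a long overlap with either.
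\item\label{true} The system is \emph{true to the framing}. That is, for each $P$ and $j$ there are $K>0$, an integer $m>3\nu$, and vectors $e_0,\dots,e_3$ with
\[ e_0+e_1+e_2+e_3=n_{Y_P},\qquad \ip{e_i}{e_i}=K,\qquad \ip{e_i}{e_{i'}}=-K/3\quad(i\ne i'), \]
such that $e_i$ is a rigid vector of $h_j(t)$ whenever $t\equiv i\nu \pmod m$. Apart from these occurrences, every vector attached to a hyperplane crossing $Y_P$ is orthogonal to $e_0,\dots,e_3$.
\end{enumerate}
\end{Definition}

\subsection{Separability in Relatively Hyperbolic Groups}

A subset of $G$ is \emph{separable} if it is closed in the profinite topology. Relatively quasiconvex subgroups of $G$ are finitely generated, as the peripheral subgroups are virtually abelian.

\begin{Theorem}\label{separable}
If $H_1,\dots,H_s$ are relatively quasiconvex in $G$ and $g_i\in G$, then $g_0H_1g_1\cdots H_sg_s$ is separable.
\end{Theorem}

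\begin{proof}
Fully relatively quasiconvex subgroups of $G$ are virtual retracts, and so are separable, by Theorem 5.8 of \cite{cdw}. By Theorem 1.7 of \cite{mmp}, each relatively quasiconvex subgroup is an intersection of such subgroups. Theorem 1.8 of Minasyan-Mineh \cite{mm} states that if finitely generated relatively quasiconvex subgroups are separable, then so are their finite products, provided products of finitely generated subgroups are separable in the peripheral subgroups. Virtually abelian groups have the latter property.
\end{proof}

An \emph{object} is a hyperplane or a flat. When measuring distances, we identify a hyperplane with its carrier. Objects form a locally finite family of convex subcomplexes, and each is cocompact under its stabilizer. The stabilizers are undistorted, hence relatively quasiconvex \cite{hru}. The \emph{incidence graph} $\Delta$ has the objects as vertices, and joins each hyperplane to the hyperplanes and flats that it crosses. It has finitely many orbits of edges.

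A statement holds for \emph{deep} $N$ if it holds for all finite index normal subgroups $N$ of $G$ contained in some fixed finite index subgroup.

\begin{Lemma}\label{deep}
Let $H$ be a finite index normal subgroup of $G$, and let $t\geq0$. The following hold for deep $N\leq H$.
\begin{enumerate}
\item Let $o,o'$ be objects and $g\in N$. If $o'$ and $go'$ are both within distance $t$ of $o$, then the pairs $(o,o')$ and $(o,go')$ lie in one $H$-orbit. In particular, distinct objects within distance $t$ lie in distinct $N$-orbits.
\item Let $s,s'$ be distinct teeth of a comb of $Y$. If a hyperplane $w$ is linked to $s$, and an $N$-translate of $w$ is linked to $s'$, then an $H$-translate of $w$ crosses $Y$. If $s$ crosses a flat $Y'$, and $s'$ crosses an $N$-translate of $Y'$, then $Y'\in HY$.
\end{enumerate}
\end{Lemma}

\begin{proof}
By normality we need only treat finitely many pairs $(o,o')$ and $(s,s')$.

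(1) The elements $g\in H$ with $go'$ within distance $t$ of $o$ form finitely many double cosets $\Stab_H(o)\,g\,\Stab_H(o')$. A deep $N$ misses those that do not contain $1$.

(2) Consider paths $s=o_0,\dots,o_l$ in $\Delta$ with $l\leq4$ and $o_l\in Hs'$. The \emph{pattern} of a path is the sequence of $H$-orbits of its oriented edges. There are finitely many patterns. Fix one path, and write $H_i=\Stab_H(o_i)$ and $o_l=g_0s'$ with $g_0\in H$. The elements $g\in H$ such that a path with this pattern joins $s$ to $gs'$ form the separable set $H_0\cdots H_lg_0$. So for deep $N$, any path of length at most $4$ from $s$ to an $N$-translate of $s'$ has the pattern of a path from $s$ to $s'$. Each hypothesis in (2) gives such a path through $w$ or $Y'$, and Lemma \ref{combs}(2) gives the conclusion.
\end{proof}

\section{Mirrors Away from the Flats}\label{thick}

In this section we construct the vectors that will make geodesics without long overlaps expanding.

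\begin{Theorem}\label{vectors}
There are an integer $\ell\geq D$, a finite dimensional Euclidean space $E$ on which $G$ acts orthogonally with finite image, and an equivariant assignment of vectors $x_o\in E$ to objects, with the following properties.
\begin{enumerate}
\item $x_o\cdot x_{o'}=1$ whenever $o,o'$ are adjacent in $\Delta$.
\item $|x_Y|^2\leq1/2$ for each flat $Y$.
\item Each geodesic of length $\ell$ without long overlaps crosses hyperplanes $w_1,\dots,w_J$ such that $|\frac1J\sum_i x_{w_i}|^2\leq1/2$.
\end{enumerate}
\end{Theorem}

The inner products will be probabilities of being connected in a sparse random family of objects. We first show that the clusters of a sparse family are quasiconvex.

The \emph{cone} $\hat o\subset\wX$ of an object $o$ is the union of all vertical rays based at vertices within $d$-distance $r$ of $o$. Cones are connected. They are uniformly quasiconvex: by Lemma \ref{transition}, an $\wX$-geodesic with endpoints in $o$ has its depth zero vertices in $\hat o$, and each excursion into a horoball stays near the vertical rays at its two ends.

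\begin{Lemma}\label{sparse}
There are constants $R_0,t_0,\kappa$ with the following property. Let $\cO$ be a family of objects such that any two members within distance $t_0$ intersect. Then each $R_0$-coarsely connected component of $\Lambda=\bigcup_{o\in\cO}\hat o$ is $\kappa$-quasiconvex in $\wX$.
\end{Lemma}

\begin{proof}
Let triangles in $\wX$ be $\delta$-slim, with $\delta\geq1$. Choose $\kappa_0$ so that a union of two intersecting cones, or of two vertical rays in one horoball, is $\kappa_0$-quasiconvex. Put $\kappa=\kappa_0+2\delta$, $T=\kappa+4\delta$, and $R_0=4T$.

Let $a\in\hat o$ and $b\in\hat o'$ be points of $\Lambda$ with $\hd(a,b)\leq R_0$. Either they lie in a common horoball, or both have depth at most $R_0$. In the second case $d(o,o')$ is bounded by a constant, which we take to be $t_0$. In both cases, every geodesic $[a,b]$ lies within $\kappa_0$ of $\Lambda$.

For $a,b\in\Lambda$, write $a\approx b$ if every geodesic $[a,b]$ lies within $\kappa$ of $\Lambda$. Suppose $a\approx b\approx c$, and let $z\in[a,c]$. Take the points of $[a,c]$ at distance $T$ on either side of $z$, and points $\lambda_\pm\in\Lambda$ within $\kappa+\delta$ of them. If an endpoint of $[a,c]$ is closer to $z$ than $T$, use that endpoint for both points on its side. Then $\hd(\lambda_-,\lambda_+)\leq R_0$. By slimness of quadrilaterals, $z$ is within $2\delta$ of $[\lambda_-,\lambda_+]$, and so within $\kappa$ of $\Lambda$. Thus $\approx$ is transitive, and it relates any two points of a component. Points of $\Lambda$ nearest to successive vertices of a geodesic between them are at most $2\kappa+1\leq R_0$ apart, so they lie in that component.
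\end{proof}

The members of $\cO$ whose cones lie in a given component form a \emph{cluster}. Intersecting members lie in the same cluster. Suppose $\cO$ is invariant under a finite index subgroup. Then the stabilizer of a cluster in that subgroup acts cocompactly on the union of its members. By Lemma \ref{sparse}, points of bounded depth on $\wX$-geodesics between orbit points stay near the orbit. Hence this stabilizer is relatively quasiconvex \cite{hru}.

\begin{Lemma}\label{morse}
There are constants $\kappa_1,\ell_1$ such that the following hold for each geodesic $\gamma$ of $X$ without long overlaps.
\begin{enumerate}
\item Let $\cO$ be as in Lemma \ref{sparse}. If two vertices of $\gamma$ lie in members of one cluster, then each vertex of $\gamma$ between them is within $d$-distance $\kappa_1$ of a member of $\cO$.
\item No subsegment of $\gamma$ of length $\ell_1$ lies within distance $\kappa_1$ of a single flat.
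\end{enumerate}
\end{Lemma}

\begin{proof}
By the remark after Lemma \ref{flats}, two vertices of $\gamma$ within distance $t$ of one flat are at most $D+2B+2+2t$ apart. Together with Lemma \ref{transition}, this bounds the $d$-length of the excursions of any $\wX$-geodesic joining vertices of $\gamma$. So $\gamma$ is a uniform quasigeodesic in $\wX$. The Morse lemma and Lemma \ref{sparse} give (1), and taking $t=\kappa_1$ gives (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{vectors}]
\textbf{Sparse families.} Choose one edge $\{o,o'\}$ from each $G$-orbit of edges of $\Delta$. Apply Lemma \ref{deep}(1) with $t=\max(t_0,2\kappa_1+1)$ to obtain $N_0$. Any two distinct members of $N_0o\cup N_0o'$ within distance $t$ then form a $G$-translate of the edge $\{o,o'\}$. In particular, Lemma \ref{sparse} applies to all subfamilies of $N_0o\cup N_0o'$, and distinct flats in this family are more than $2\kappa_1+1$ apart.

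Let $\mathcal B$ be the finite set of all $G$-translates of these families, and put $b=|\mathcal B|$. Each family in $\mathcal B$ contains edges from only one orbit. So there are $G$-invariant weights $0<\mu(\cO)\leq2b$ such that the families containing a given edge have total weight $1$ if the edge joins two hyperplanes, and total weight $2b$ otherwise. The sum of all the weights is at most $2b^2$.

Let $C$ bound the number of hyperplanes within distance $\kappa_1$ of a segment of length $\ell_1$. Choose $\theta\in(0,1)$, then an integer $J$, and then an integer $\ell\geq D$, so that
\begin{equation}\label{choice}
2b^2\Big(C\theta+\frac1{\theta J}\Big)\leq\frac12,\qquad \ell\geq(J+1)\ell_1+J\big(C(J+1)+1\big).
\end{equation}
Choose a deep $N_1\leq N_0$ so that distinct hyperplanes within distance $\ell+2\kappa_1$ lie in distinct $N_1$-orbits.

\textbf{Random subfamilies.} Declare each $N_1$-orbit of hyperplanes \emph{open} with probability $\theta$, independently. There are finitely many outcomes $\Omega$, and $G$ permutes them preserving probabilities. For $\cO\in\mathcal B$, let $\cO(\Omega)$ consist of the flats and the open hyperplanes of $\cO$.

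The $N_1$-stabilizers of clusters of $\cO(\Omega)$ are separable. Also, there are finitely many $N_1$-orbits of pairs of hyperplanes within distance $\ell$. Hence for a deep $N_2\leq N_1$ the following holds for all $\cO$ and $\Omega$: if two hyperplanes within distance $\ell$ lie in distinct clusters of $\cO(\Omega)$, then these clusters lie in distinct $N_2$-orbits.

Let $E$ have an orthonormal basis $\delta(\cO,\Omega,Z)$, where $Z$ ranges over the $N_2$-orbits of clusters of $\cO(\Omega)$. This basis is finite and $G$ permutes it. Write $[o]$ for the orbit of the cluster containing $o$, and put
\[ z_o=\sum_{(\cO,\Omega)\,:\,o\in\cO(\Omega)}\sqrt{\mu(\cO)\Pr(\Omega)}\;\delta(\cO,\Omega,[o]). \]
Define $x_w=z_w/\theta$ for hyperplanes and $x_Y=z_Y/(2b)$ for flats. Adjacent objects lie in the same cluster whenever both are present. In a family containing both, this has probability $\theta^2$ for two hyperplanes and $\theta$ for a hyperplane and a flat. So (1) follows from the choice of weights. Also $|x_Y|^2\leq 2b^2/(2b)^2$, which is (2), and $|x_w|^2\leq2b^2/\theta$.

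\textbf{Distant hyperplanes.} Let $\gamma$ be as in (3). Mark $J+1$ subsegments of length $\ell_1$, separated by $J$ gaps of length greater than $C(J+1)$. In the $i$th gap, choose an edge whose hyperplane $w_i$ is more than $\kappa_1$ from every marked segment.

Fix $i<j$ and a family $\cO\in\mathcal B$ containing $w_i$ and $w_j$. The flats of $\cO$ are far apart, so by Lemma \ref{morse}(2) a marked segment between the two gaps contains a vertex $z$ more than $\kappa_1$ from all of them. Suppose $w_i$ and $w_j$ lie in one cluster of $\cO(\Omega)$. By Lemma \ref{morse}(1), one of the at most $C$ hyperplanes within distance $\kappa_1$ of $z$ is open. This hyperplane, $w_i$, and $w_j$ lie in three distinct $N_1$-orbits, so the event has probability at most $C\theta^3$. By the choice of $N_2$ we get $x_{w_i}\cdot x_{w_j}\leq2b^2C\theta$. Now (3) follows from \eqref{choice}.
\end{proof}

\section{Coloring the Flats}\label{coloring}

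A mirror system has only finitely many null vectors, so many flats must share one. We want the vectors on the teeth of a comb of $Y$ to add up to $n_Y$. If every tooth crossed some flat with null vector $n'$, then $n'$ would be orthogonal to $n_Y$ and hence equal to it. The following proposition avoids this obstruction.

\begin{Proposition}\label{colors}
Let $G_1$ be a finite index normal subgroup of $G$. There is an equivariant map $c$ from the set of flats onto a finite $G$-set of \emph{colors} with the following properties.
\begin{enumerate}
\item Flats of the same color lie in the same $G_1$-orbit.
\item Let $s,s'$ be distinct teeth of a comb of $Y$. If $s$ crosses $Y_1$, $s'$ crosses $Y_2$, and $c(Y_1)=c(Y_2)$, then $c(Y_1)=c(Y)$.
\end{enumerate}
\end{Proposition}

\begin{proof}
Choose finite index normal subgroups $G\geq G''\geq G'\geq G_1$, shrinking $G_1$ if necessary, so that each satisfies Lemma \ref{deep} with $t=0$ and with $H$ the preceding group.

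\textbf{A Coxeter group.} Let $S$ be the set of $G'$-orbits of hyperplanes. Let $W$ be the right-angled Coxeter group on $S$ in which two generators commute when they have crossing representatives. Label each edge of $X$ by the orbit of its hyperplane. By Lemma \ref{deep}(1), the edges at a vertex have distinct labels, and two of them span a square iff their labels commute. Let $\omega(x,x')\in W$ be the product of the labels along any path from $x$ to $x'$.

The group $W$ acts on the right on the vertices of $X$. A generator moves a vertex across the edge with that label if there is one, and otherwise fixes it. The relations of $W$ hold by the property of squares just noted. This action commutes with $G'$, and $x\cdot\omega(x,x')=x'$. Let $U\leq W$ be a finite index subgroup which acts trivially on the finite set of $G_1$-orbits of vertices and is mapped into itself by every endomorphism of $W$. One can take the intersection of the kernels of all homomorphisms to a suitable finite group.

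For $S'\subset S$, write $W_{S'}=\langle S'\rangle$. For a hyperplane $s$, let $\lk s$ be the set of orbits of hyperplanes crossing $s$. For a flat $Y$, let $S(Y)$ be the set of labels that do not occur on any edge leaving $Y$. By Lemma \ref{deep}(1) for $G''$, the hyperplane of such an edge has no $G''$-translate crossing $Y$. So all edges of $Y$ have labels in $S(Y)$. By Lemma \ref{deep}(2) for $G'$ we also get
\begin{equation}\label{links}
\lk s\cap\lk s'\subset S(Y)\qquad\text{for distinct teeth $s,s'$ of a comb of $Y$.}
\end{equation}

\textbf{The colors.} Give $Y_1$ and $Y_2$ the same color if they lie in one $G'$-orbit and $\omega(y_1,y_2)\in W_{S(Y_1)}U$ for vertices $y_i\in Y_i$. The choice of vertices does not matter. This is an equivalence relation with finitely many classes. It is $G$-invariant because $G$ acts on $W$ by automorphisms, and these preserve $U$.

For (1), suppose $Y_2=gY_1$ has the color of $Y_1$, where $g\in G'$, and let $y$ be a vertex of $Y_1$. The group $W_{S(Y_1)}$ preserves the vertex set of $Y_1$, and $U$ preserves $G_1$-orbits. So $gy=y\cdot\omega(y,gy)$ lies in $g_1Y_1$ for some $g_1\in G_1$. Intersecting $G'$-translates of a flat coincide, so $Y_2=g_1Y_1$.

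For (2), part (1) and Lemma \ref{deep}(2) for $G_1$ show that $Y_1,Y_2\in G'Y$. Put $S'=S(Y)$. Choose $y\in Y$ and $y_1\in Y_1$ on one side of the carrier of $s$. Choose $y'\in Y$ and $y_2\in Y_2$ on one side of the carrier of $s'$. Then $\omega(y,y_1)\in W_{\lk s}$, and
\[ \omega(y,y_1)=\omega(y,y')\,\omega(y',y_2)\,\omega(y_2,y_1)\in W_{S'}W_{\lk s'}W_{S'}U. \]
Apply the retraction $W\to W_{\lk s}$ that kills the other generators. By \eqref{links} we obtain $\omega(y,y_1)\in W_{S'}U$, so $c(Y_1)=c(Y)$.
\end{proof}

\section{Constructing a Framed Mirror System}\label{construction}

We now prove Proposition \ref{step1}. We first use the previous two sections to define the null vectors and one soft vector for each hyperplane. We then split each null vector among the teeth of every comb.

\textbf{Types.} Take $E$, $x_o$, and $\ell$ from Theorem \ref{vectors}. Choose a deep $G_1\leq G_0$ which acts trivially on $E$, and such that distinct flats within distance $2\ell$ lie in distinct $G_1$-orbits. Color the flats by Proposition \ref{colors}. Let $H\leq G_1$ be a finite index normal subgroup of $G$ acting trivially on colors. Let $G_2\leq H$ satisfy Lemma \ref{deep}, with $t$ an upper bound for the distances between $h_j(0)$ and $h_j(i)$, $0\leq i\leq3\nu$, in all the framings.

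The \emph{type} of a hyperplane or a comb is its $G_2$-orbit. Two hyperplane types \emph{cross}, or are \emph{linked}, if this is true of some representatives. A type \emph{meets} a color if its members cross flats of that color. Lemma \ref{deep} and Proposition \ref{colors} give the following, where the color of a comb is the color of its flat.
\begin{enumerate}[(T1)]
\item No type crosses itself. The teeth of a comb have distinct types, no two of which cross.
\item A type which does not meet the color of a comb is linked to at most one of its four tooth types.
\item A color other than the color of a comb is met by at most one of its four tooth types.
\end{enumerate}

\textbf{The initial vectors.} Let $V_0$ be the orthogonal sum of a line $\RR v_0$ with $\ip{v_0}{v_0}=-1$, the space $E$, and a Euclidean space with an orthonormal basis $\delta_s,\delta_c$ indexed by hyperplane types $s$ and colors $c$. For $w$ of type $s$ and $Y$ of color $c$, put
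\[ u_w=u_s=v_0+x_w+\tfrac12\delta_s,\qquad n_Y=n_c=v_0+x_Y+\sqrt{1-|x_Y|^2}\,\delta_c. \]
The vectors $u_s,n_c$ are linearly independent and the $n_c$ are null. So $\ip{n_c}{n_{c'}}<0$ when $c\neq c'$. By Theorem \ref{vectors}, we have $u_s\perp u_{s'}$ when $s$ crosses $s'$, and $u_s\perp n_c$ when $s$ meets $c$. For the hyperplanes in Theorem \ref{vectors}(3), the mean of the $u_{w_i}$ has square at most $-1+\frac12+\frac14$, so it is timelike.

\textbf{Vectors for the teeth.} Let $\mathcal I$ consist of two copies of each comb type, one labeled rigid and one soft. Each $I\in\mathcal I$ has a color $c(I)$ and tooth types $I_0,\dots,I_3$. Let $V_I$ be a copy of $\RR^3$, and let $d_{I,0},\dots,d_{I,3}\in V_I$ be unit vectors forming a regular tetrahedron centered at the origin. Put
\[ V=V_0\oplus\bigoplus_{I\in\mathcal I}V_I,\qquad e_{I,i}=\tfrac14n_{c(I)}+d_{I,i}. \]
Then $\sum_ie_{I,i}=n_{c(I)}$. The finite group $G/G_2$ acts on $V$, with $gd_{I,i}=d_{gI,i}$. This is the action $\sigma$.

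\begin{Lemma}[Matching the null vectors]\label{matching}
The form on $V_0$ extends to an invariant symmetric form on $V$ which vanishes on each $V_I\times V_I$ and satisfies:
\begin{enumerate}[(a)]
\item $e_{I,i}\perp u_s$ if $I_i$ is linked to $s$.
\item $e_{I,i}\perp n_c$ if $I_i$ meets $c$.
\item $e_{I,i}\perp e_{I',i'}$ if $I\ne I'$ and $I_i$ is linked to $I'_{i'}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
The conditions are affine and $G$-invariant. So it suffices to find any solution and then average it over $G/G_2$.

Fix $I$, and write $c=c(I)$. Defining the form on $V_I\times V_0$ amounts to choosing four functionals $\ip{e_{I,i}}{\cdot}$ on $V_0$ with sum $\ip{n_c}{\cdot}$. By linear independence we may choose their values on each $u_s$ and each $n_{c'}$ separately. If $s$ meets $c$, then $\ip{n_c}{u_s}=0$ and we take all four values on $u_s$ to be zero. Otherwise (T2) provides a tooth type not linked to $s$. We give that tooth the whole value $\ip{n_c}{u_s}$, and give the others zero. Similarly, all four values on $n_c$ are zero. For $c'\ne c$, we use (T3) to give the whole value $\ip{n_c}{n_{c'}}$ to one tooth not meeting $c'$. This proves (a) and (b).

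Now fix an unordered pair $I\neq I'$, with colors $c,c'$. Defining the form on $V_I\times V_{I'}$ amounts to choosing a $4\times4$ matrix $\ip{e_{I,i}}{e_{I',i'}}$ whose row sums are $\ip{e_{I,i}}{n_{c'}}$ and whose column sums are $\ip{n_c}{e_{I',i'}}$. If $c=c'$, take the zero matrix. Otherwise, one row $i_0$ and one column $i_0'$ must have sum $\lambda=\ip{n_c}{n_{c'}}$, and all other sums must vanish.

Form a bipartite graph on the teeth of $I$ not meeting $c'$ and the teeth of $I'$ not meeting $c$, joining two teeth when their types are not linked. By (T3), each side has at least three vertices. By (T2), the missing edges form a matching. So the graph is connected, and it contains $i_0$ and $i_0'$. Take a simple path between them. Place the entries $\lambda,-\lambda,\dots,\lambda$ on its edges and zero elsewhere. This matrix has the required sums and satisfies (c).
\end{proof}

\begin{proof}[Proof of Proposition \ref{step1}]
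Add to the form of Lemma \ref{matching} the standard inner product of each $V_I$, multiplied by $K>0$. This preserves (a)--(c). For large $K$ the Schur complement of the block $V_0$ is positive definite, so $V$ is Lorentzian. By (b) we have $\ip{e_{I,i}}{e_{I,i}}=K$, and $\ip{e_{I,i}}{e_{I,i'}}=-K/3$ for $i\ne i'$.

To a hyperplane of type $s$, attach the soft vector $u_s$ and all the vectors $e_{I,i}$ with $I_i=s$. The latter are rigid or soft according to the label of $I$. Condition (\ref{orth}) of Definition \ref{system} follows from (a), (c), (T1), and the orthogonality of the $u_s$ for crossing types. Condition (\ref{through}) follows from (b) and the corresponding property of the $u_s$.

For (\ref{spans}), the geodesic crosses all teeth of a comb of $Y$. Let $I$ be the soft copy of its type. Any two hyperplanes crossing $Y$ are linked, so by (c) the vectors $e_{I,i}$ are fixed by $R_w$ for each $w$ crossing $Y$. Hence they lie in $A_\gamma$, and so does their sum $n_Y$.

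For (\ref{true}), let $I$ be the rigid copy of the type of the $j$th basic comb of $Y_P$, and put $e_i=e_{I,i}$. By Lemma \ref{deep}(1), a hyperplane of type $I_i$ which crosses $Y_P$ is a $P_0$-translate of $h_j$. The elements $q\in P_0$ for which $qh_j$ has the type of $h_j$ form a subgroup $\chi_j^{-1}(m\ZZ)$ of finite index, and $m>3\nu$ by the choice of $t$. So the hyperplanes of type $I_i$ crossing $Y_P$ are exactly those listed in (\ref{true}). The remaining assertion follows from (a) and (c).

It remains to arrange (\ref{dichotomy}), which we do by increasing $K$. Let $R$ be a product of at most $2\ell$ of the maps $R_w$, and let $y,y'\in V_0$. The number of reflections in $R$ is bounded independently of $K$. Inner products between vectors $e_{I,i}$ are $O(K)$, and their inner products with $y$ and $y'$ are independent of $K$. By induction on the number of reflections, $Ry-y$ is a combination of the $e_{I,i}$ with coefficients $O(1/K)$. Thus
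\begin{equation}\label{small}
\ip{Ry}{y'}=\ip{y}{y'}+O(1/K).
\end{equation}

Let $\gamma=\gamma_1\gamma_2$ be a geodesic with both halves of length $\ell$. There are finitely many orbits of these. Suppose one half has no long overlap. Then $A_\gamma$ contains vectors $R_iu_{w_i}$, with $w_i$ as in Theorem \ref{vectors}(3) and each $R_i$ an initial product of the maps $R_w$ along $\gamma$. By \eqref{small} their sum is timelike for large $K$. Suppose instead that $\gamma$ has long overlaps with distinct flats $Y,Y'$. These have different colors by the choice of $G_1$. By (\ref{spans}), the space $A_\gamma$ contains $Rn_Y$ and $R'n_{Y'}$ for initial products $R,R'$. Their sum is again timelike for large $K$. So $\gamma$ is expanding in both cases, which proves (\ref{dichotomy}).
\end{proof}

\section{The Representation of a Framed Mirror System}\label{representation}

In this section we prove Proposition \ref{step2}. Fix a framed mirror system. Let $N$ be a normal subgroup of $G$ contained in $G_0\cap\ker\sigma$, either of finite index or trivial. We construct an equivariant map $f_N$ from $\wX$ to a hyperbolic space. We show that it is a quasi-isometric embedding when $N$ is trivial, and deduce the same for deep $N$.

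\textbf{The representation.} Enlarge $V$ to $V_N$ by adding a basis vector $\eta(Nw,a)$ for each $N$-orbit of hyperplanes $Nw$ and each soft vector $a$ of $w$. The new vectors have square $2$, and are orthogonal to $V$ and to each other. Extend $\sigma$ by permuting them. Let $\HH_N\subset V_N$ be the sheet of the hyperboloid containing $v_0$. If $N$ has finite index then $\HH_N$ is finite dimensional. If $N$ is trivial it is an increasing union of finite dimensional hyperbolic spaces.

Let $r_w$ be the product of $R_w$ and the reflections in the spacelike vectors $a+\eta(Nw,a)$, for $a$ a soft vector of $w$. Crossing hyperplanes lie in distinct $N$-orbits. So by Definition \ref{system}(\ref{orth}), the $r_w$ are involutions which commute for crossing hyperplanes. Fix a base vertex $x_0$. If an edge path from $x_0$ to $x$ crosses $w_1,\dots,w_l$, put $\tau(x)=r_{w_1}\cdots r_{w_l}$. This is well defined because $X$ is simply connected. Since $\sigma(g)r_w\sigma(g)^{-1}=r_{gw}$, the formula
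\[ \rho_N(g)=\tau(gx_0)\sigma(g) \]
defines a homomorphism $G\to\Isom(\HH_N)$.

By Definition \ref{system}(\ref{through}), the null vector $\hat n_Y=\tau(x)n_Y$ is the same for all vertices $x$ of a flat $Y$. For $(x,k)$ in the horoball over $Y$, put
\begin{equation}\label{map}
f_N(x,k)=2^{-k}\tau(x)v_0+\tfrac12(2^k-2^{-k})\hat n_Y.
\end{equation}
This is a $\rho_N$-equivariant map from the vertices of $\wX$ to $\HH_N$.

\begin{Lemma}\label{horoball}
The map $f_N$ is Lipschitz, and it restricts to a quasi-isometric embedding of each horoball. The constants are independent of $N$.
\end{Lemma}

\begin{proof}
It suffices to treat $Y=Y_P$. In the upper half-space model with $\hat n_Y$ at infinity, \eqref{map} reads $f_N(x,k)=(F(x),2^k)$ for a map $F$ to Euclidean space. By the usual distance formulas in the two horoballs, it is enough to show that $F$ is a Lipschitz quasi-isometric embedding of $Y$ with uniform constants. It is uniformly Lipschitz because $\ip{r_wv_0}{v_0}$ does not depend on $N$.

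Let a geodesic of $Y$ from $x$ to $x'$ cross $w_1,\dots,w_l$. The points $v_0$ and $v=r_{w_l}\cdots r_{w_1}v_0$ lie on the horosphere $\ip{\cdot}{n_Y}=-1$, and $|F(x)-F(x')|^2=\ip{v-v_0}{v-v_0}$. Choose $j$ as in Lemma \ref{combs}(1), and take $e_0,\dots,e_3$ from Definition \ref{system}(\ref{true}). The coordinates $t_i=\ip{\cdot}{e_i}$ map the horosphere to the Euclidean 3-space $\{\sum t_i=-1\}$. This map is uniformly Lipschitz, by the Cauchy--Schwarz inequality in $n_Y^\perp$.

If $e_i$ is attached to a hyperplane $w$ crossing $Y$, then $r_w$ acts on these coordinates by the Euclidean reflection
\[ s_i\colon\quad t_i\mapsto-t_i,\qquad t_{i'}\mapsto t_{i'}+\tfrac23t_i\quad(i'\ne i). \]
For all other $w$ crossing $Y$, it leaves them unchanged. Along our geodesic the $s_i$ occur in cyclic order, or its reverse, and their number is bounded below by an increasing linear function of $l$.

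We claim $s_3s_2s_1s_0$ has no fixed point. The only linear relation among the four reflection directions is that their sum is zero. So at a fixed point, the coordinate $t_i$ has the same value $\lambda$ each time $s_i$ is applied. This forces $(t_0,\dots,t_3)=(\lambda,\lambda/3,-\lambda/3,-\lambda)$, whose sum is not $-1$. A Euclidean isometry without a fixed point has positive translation length. Hence $|F(x)-F(x')|$ is bounded below by an increasing linear function of $l$, independent of $N$.
\end{proof}

\textbf{Transport.} Let $T_w\colon V\to V$ be $r_w$ followed by orthogonal projection to $V$. It is independent of $N$ and preserves the future cone. Put $Q(y)=-\ip yy$. Since $r_w$ preserves $Q$,
\begin{equation}\label{gain}
Q(T_wy)=Q(y)+\sum_a\frac{8\ip ya^2}{(\ip aa+2)^2},
\end{equation}
where $a$ ranges over the soft vectors of $w$. If the sum vanishes, then $T_wy=R_wy$. If $w$ crosses $Y$, then $T_w$ fixes $n_Y$ and preserves $\ip{\cdot}{n_Y}$.

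For a geodesic $\gamma$ from $x$ to $x'$ crossing $w_1,\dots,w_l$, put $T_\gamma=T_{w_l}\cdots T_{w_1}$. If the $w_i$ lie in distinct $N$-orbits, then no coordinate $\eta$ is used twice, and
\begin{equation}\label{pairing}
\ip{\tau(x)y}{\tau(x')y'}=\ip{T_\gamma y}{y'}\qquad\text{for } y,y'\in V.
\end{equation}
This always applies when $N$ is trivial.

By \eqref{gain}, the quadratic form $Q(T_\gamma y)-Q(y)$ is positive semidefinite, and its kernel is $A_\gamma^\perp$. Let $|y|^2=\ip yy+2\ip y{v_0}^2$, which is an invariant Euclidean norm on $V$ with $Q(y)\leq|y|^2$.

\begin{Lemma}\label{growth}
There is $\epsilon>0$ such that the following hold for all $y$ in the closed future cone of $V$.
\begin{enumerate}
\item If $\gamma$ has length $\ell$ and lies in a flat $Y$, then $Q(T_\gamma y)\geq Q(y)+\epsilon\ip y{n_Y}^2$.
\item If $\gamma$ has length $2\ell$ and is expanding, then $Q(T_\gamma y)\geq Q(y)+\epsilon|y|^2$. Moreover, $\ip{T_\gamma y}{n_Y}^2\geq\epsilon\, Q(T_\gamma y)$ for every flat $Y$.
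\end{enumerate}
\end{Lemma}

\begin{proof}
There are finitely many cases up to the action of $G$. In (1), the kernel $A_\gamma^\perp$ lies in $n_Y^\perp$ by Definition \ref{system}(\ref{spans}). In (2), the kernel is spacelike, so the first inequality follows by compactness. It implies that $z=T_\gamma y$ satisfies $|z|^2\leq CQ(z)$ for a uniform $C$. Splitting $z$ into its time and space components gives $|\ip z{n_Y}|\geq Q(z)/(2|z|)$, and the second inequality follows.
\end{proof}

\begin{Lemma}\label{model}
When $N$ is trivial, $f=f_N$ is a quasi-isometric embedding of $\wX$.
\end{Lemma}

\begin{proof}
We use $\alpha,C$ for uniform positive constants, which may change from line to line. Consider a geodesic $\gamma=\gamma_1\cdots\gamma_m$ of $X$ divided into pieces of length $\ell$. Given a future vector $y_0\in V$, put $y_i=T_{\gamma_i}y_{i-1}$. The numbers $Q(y_i)$ are nondecreasing.

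Call $i$ a \emph{break} if $\gamma_i\gamma_{i+1}$ is expanding. The breaks divide $\gamma$ into \emph{runs} $\gamma_{i+1}\cdots\gamma_j$. By Definition \ref{system}(\ref{dichotomy}), if a run has at least two pieces, then they all have a long overlap with one flat and with no other. By convexity, all of them except the first and last lie in that flat.

\textbf{Vertices of $X$.} We show that
\begin{equation}\label{vertices}
d_{\HH}(f(x),f(x'))\geq\alpha\,\hd(x,x')-C\qquad\text{for vertices $x,x'$ of $X$.}
\end{equation}
After moving $x'$ a bounded distance, we may join $x$ to $x'$ by a geodesic $\gamma$ as above. Take $y_0=v_0$. If there are $b$ breaks, then Lemma \ref{growth}(2), applied at every other break, gives $Q(y_m)\geq(1+\epsilon)^{b/2}$.

Now consider a run $\gamma_{i+1}\cdots\gamma_j$ with $j-i\geq3$, and let $Y$ be its flat. We have $\ip{y_{i+1}}{n_Y}^2\geq\alpha\, Q(y_{i+1})$. If $i$ is a break, this is Lemma \ref{growth}(2). If $i=0$, it holds because $y_1$ is one of finitely many timelike vectors. The inner product with $n_Y$ does not change along pieces lying in $Y$. So Lemma \ref{growth}(1) gives
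\[ Q(y_{j-1})\geq\big(1+\alpha(j-i-2)\big)Q(y_{i+1}). \]
The endpoints of any run are at $\hd$-distance at most $C+C\log(j-i)$. Summing over the $b+1$ runs gives $\hd(x,x')\leq C+C\log Q(y_m)$. By \eqref{pairing},
\[ \cosh d_{\HH}(f(x),f(x'))=-\ip{y_m}{v_0}\geq\sqrt{Q(y_m)}. \]
This proves \eqref{vertices}.

\textbf{Distinct flats.} We show that
\begin{equation}\label{centers}
-\ip{\hat n_Y}{\hat n_{Y'}}\geq\alpha\qquad\text{for }Y\ne Y'.
\end{equation}
Choose a vertex in each flat far from the projection of the other. A geodesic between them begins with a long segment in $Y$ and ends with a long segment in $Y'$. Trim it to a geodesic $\gamma$ as above with $\gamma_1\subset Y$, $\gamma_m\subset Y'$, and $m\geq2$. Since $Y\neq Y'$, there is at least one break. Let $i$ be the first and $j$ the last, and take $y_0=n_Y$. The pieces before $\gamma_i$ lie in $Y$, so $y_{i-1}=n_Y$ and $Q(y_{i+1})\geq\epsilon$. The pieces after $\gamma_{j+1}$ lie in $Y'$, so
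\[ \ip{y_m}{n_{Y'}}^2=\ip{y_{j+1}}{n_{Y'}}^2\geq\epsilon\, Q(y_{j+1})\geq\epsilon^2. \]
Now \eqref{pairing} gives \eqref{centers}.

\textbf{Arbitrary vertices.} The flats cover $X$, so it suffices to consider vertices $z=(x,k)$ and $z'=(x',k')$ of positive depth. If they lie in one horoball, use Lemma \ref{horoball}. Otherwise expand $\ip{f(z)}{f(z')}$ using \eqref{map}. All four terms are nonpositive, so \eqref{centers} gives
\[ d_{\HH}(f(z),f(z'))\geq(k+k')\log2-C. \]
By \eqref{vertices} and the triangle inequality,
\[ d_{\HH}(f(z),f(z'))\geq\alpha\,\hd(x,x')-(k+k')\log2-C. \]
Add twice the first inequality to the second, and use $\hd(z,z')\leq\hd(x,x')+k+k'$.
\end{proof}

We now complete the proof of the main theorem.

\begin{proof}[Proof of Proposition \ref{step2}]
Fix quasi-isometry constants that work in both Lemma \ref{horoball} and Lemma \ref{model}. There is $L$ such that, in a real hyperbolic space of any dimension, an $L$-local quasigeodesic with these constants is a uniform global quasigeodesic \cite{cdp}.

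Suppose $z=(x,k)$ and $z'=(x',k')$ satisfy $\hd(z,z')\leq L$ and do not lie in a common horoball. Then $k,k'\leq L$, so $d(x,x')$ is bounded in terms of $L$. By Lemma \ref{deep}(1), we can choose $N$ of finite index so that, for all such pairs, the hyperplanes separating $x$ from $x'$ lie in distinct $N$-orbits. By \eqref{map} and \eqref{pairing}, the distance from $f_N(z)$ to $f_N(z')$ is then the same as when $N$ is trivial. Pairs in a common horoball are covered by Lemma \ref{horoball}. So $f_N$ takes geodesics to $L$-local quasigeodesics, and it is a quasi-isometric embedding of $\wX$ in the finite dimensional space $\HH_N$.

It follows that $\rho_N$ has discrete image and finite kernel. Moreover, $f_N$ induces an equivariant homeomorphism from the Bowditch boundary of $(G,\PP)$ onto the limit set. Hence every limit point is conical or bounded parabolic, and the stabilizers of the parabolic points are the conjugates of members of $\PP$. This is geometrical finiteness \cite{bow93}.

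Finally, $G$ is residually finite, so the kernel of $\rho_N$ injects in a finite quotient of $G$. Add the regular representation of this quotient to $V_N$ as a positive definite summand. The resulting representation is faithful and has the same limit set.
\end{proof}

\section{Classification of Virtually Kleinian 3-Manifold Groups}\label{finale}

We finish with the applications stated in the introduction.

\begin{proof}[Proof of Theorem \ref{classification}]
In a Kleinian group, solvable subgroups and centralizers of infinite order elements are elementary, and hence virtually abelian. Suppose neither (1) nor (2) holds. By geometrization, either $M$ is a Nil or Sol manifold, or it has a Seifert fibered piece with hyperbolic base orbifold. In the first case $\pi_1M$ is virtually solvable but not virtually abelian. In the second, every finite index subgroup of $\pi_1M$ contains $F_2\times\ZZ$. So no finite index subgroup is Kleinian.

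Conversely, finitely generated free abelian groups and finite volume hyperbolic 3-manifold groups are geometrically finite. So suppose $M$ is nongeometric and satisfies (2). Then $\pi_1M$ is hyperbolic relative to the groups of its boundary tori and of the tori and Klein bottles of the decomposition \cite{dah}. Also $M$ is a mixed manifold in which every Seifert fibered block is adjacent to a hyperbolic block, so it is chargeless in the sense of \cite{tid}. The main theorem of \cite{tid} states that such a manifold has virtually compact special fundamental group. Apply our main theorem to a cubulated finite index subgroup.
\end{proof}

\begin{proof}[Proof of Corollary \ref{limit}]
By Kharlampovich-Myasnikov \cite{km}, a limit group embeds in a group $L_m$ obtained from a finitely generated free group $L_0$ by a sequence of extensions
\[ L_{i+1}=L_i*_{C_i}(C_i\times\ZZ), \]
where $C_i$ is the centralizer of a nontrivial element. We may assume $m\geq1$. Dahmani \cite{dah} proved that each $L_i$ is hyperbolic relative to representatives of its maximal noncyclic abelian subgroups, and that its finitely generated subgroups are relatively quasiconvex.

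Suppose $L_i$ is the fundamental group of a compact nonpositively curved cube complex $X_i$. The subgroup $C_i$ is fully relatively quasiconvex, so by \cite{sw} it is represented by a local isometry $Z\to X_i$ with $Z$ compact. Join $X_i$ to $Z\times S^1$ by the cylinder $Z\times[0,1]$. Both attaching maps are local isometries, so the result is nonpositively curved, and its fundamental group is $L_{i+1}$. By induction $L_m$ is cubulated. By the main theorem it is a geometrically finite Kleinian group with the given peripheral structure. Its relatively quasiconvex subgroups are then geometrically finite by Hruska \cite{hru}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{anosov}]
Let $G'$ be a cubulated normal subgroup of index $l$. Induce the representation of $G'$ given by the main theorem to a representation of $G$ on $(\RR^{n,1})^l$. On each summand, $G'$ acts geometrically finitely with the peripheral structure induced by $\PP$. So each point of the Bowditch boundary determines a null line in each summand. Send the point to the sum of these $l$ lines and to the orthogonal complement of that sum. These maps are continuous and $G$-equivariant. They are transverse and strongly dynamics preserving because this holds in each summand. After adding a sign character to make determinants equal to $1$, this is the definition in \cite{zz} of a representation which is $P_l$-Anosov relative to $\PP$.
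\end{proof}

\end{document}
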